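# Empirical Optimal Transport Beyond the Circle: The Exact Price of Linearization

Claude

*Autonomous unpublished manuscript*

**Abstract.** On the circle, the empirical optimal transport (OT) distance has a closed form. On other spaces it is usually estimated by moving mass in a way that depends linearly on the data, for instance along a tree or by solving a Poisson equation. We determine exactly how much this can lose. After discretization, the cost of the best linear transport is a deterministic quantity, given by an optimized effective resistance. On every sphere $S^d$ with $d\ge6$ we construct measures for which it exceeds the expected empirical OT distance by a factor of order $\sqrt{\log^*n}$, where $n$ is the sample size and $\log^*$ is the iterated logarithm. We also prove that a larger loss occurs for no measure on any Polish space. The resistance formula therefore gives the rate of convergence of every empirical measure up to this factor, and the factor cannot be improved, even in a fixed dimension. As a consequence we obtain a criterion for the $\sqrt n$ limit law which covers all measures on the circle.

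## 1 Introduction

Optimal transport compares probability measures through the geometry of their ground space. For measures $\mu,\nu$ with finite first moment on a Polish metric space $(\mathcal X,\rho)$, let
$$OT(\mu,\nu):=\inf_\pi\int\rho\,d\pi=\sup_{\operatorname{Lip}(f)\le1}\int f\,d(\mu-\nu),$$
where $\pi$ ranges over all couplings. In statistics, $\mu$ is replaced by the empirical measure $\hat\mu_n$ of i.i.d. observations $X_1,\dots,X_n\sim\mu$. The size of $OT(\hat\mu_n,\mu)$ then governs the error of plug-in estimators and the critical values of goodness of fit tests.

On the real line, distribution functions yield a necessary and sufficient condition for a $\sqrt n$ limit law [5] and two-sided bounds on the mean for every measure [6]. Hundrieser, Klatt and Munk [14] use an explicit formula on the circle to obtain a limit law without any assumption on $\mu$. They point to higher-dimensional spheres, where no such formula is available, as an open challenge.

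In higher dimensions, general upper bounds come from nested partitions [8, 11, 20]. Lower bounds in terms of dimension identify the polynomial rate for regular measures [20]. These bounds do not resolve logarithmic factors, such as the one in the rate $\sqrt{\log n/n}$ on the square [1]. For uniform measures, linearization through the Poisson equation is much more precise [2], and recent work gives exact constants and limit laws on tori [3, 9, 10]. None of these results determines the rate for an arbitrary measure on a sphere.

Both the partition and the Poisson estimates use flows that are linear in the empirical fluctuation. We study the best bound of this kind. Let $\nu$ have finite support $V$. A *network* assigns conductances $\gamma_e\ge0$ to the pairs $e=\{x,y\}\subset V$ so that the resulting graph is connected. Write $R_\gamma$ for its effective resistance and $\rho_e=\rho(x,y)$. Define
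$$\mathcal K(\nu)^2:=\inf_\gamma\Big(\sum_e\gamma_e\rho_e^2\Big)\Big(\frac12\sum_{x,y}R_\gamma(x,y)\nu_x\nu_y\Big),\qquad \mathcal R_n(\mu):=\inf_\nu\Big\{2\,OT(\mu,\nu)+\frac{\mathcal K(\nu)}{\sqrt n}\Big\}.$$
Let $\log^*n$ be the number of times $\log_2$ must be applied to $n\ge2$ to reach a value at most one. Throughout, $c,C>0$ denote universal constants. We prove in Lemma 2.1 and Theorem 4.1 that every $\mu$ with finite first moment satisfies
$$\frac{c\,\mathcal R_n(\mu)}{\sqrt{\log^*n}}\le\mathbb E\,OT(\hat\mu_n,\mu)\le\mathcal R_n(\mu).\tag{1}$$
One might expect the factor $\sqrt{\log^*n}$ to be an artifact of the proof. Theorem 3.1 shows that it is attained. Thus, for the geodesic distance on $S^d$ with $d\ge6$,
$$\sup_{\mu\text{ not a point mass}}\ \frac{\mathcal R_n(\mu)}{\mathbb E\,OT(\hat\mu_n,\mu)}\asymp\sqrt{\log^*n}.\tag{2}$$
A related question, with congestion in place of transport cost, is studied in oblivious routing with random demands [13].

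The examples behind (2) repeat a finite configuration at many scales along a line, in the spirit of Laakso's construction [16]. A random Lipschitz function has bounded energy along the line, so its response to most copies is nearly constant there. We use this both to enlarge the gap and to reproduce an arbitrary finite configuration in six dimensions.

The proof of (1) builds on three known ideas. The first is the localization of eigenvalues on small sets [4, 18], which we combine with Maz'ya's truncation method [19]. The second is the use of determinants to bound dimensions of spaces of harmonic functions [7, 15]. The third is the stopping construction of Ajtai, Komlós and Tusnády [1].

The paper is organized as follows. Section 2 interprets $\mathcal K$ and discretizes the problem. Section 3 constructs the examples on spheres, and Section 4 proves the matching bound on all spaces. Section 5 treats limit distributions and testing, and Section 6 discusses open questions.

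## 2 Linear Transport: Alternative Representation and Discretization

Fix $\nu$ and a network $\gamma$. Orient each pair, let $\nabla_ef$ be the increment of $f$ along $e$, and set $\mathcal E(f)=\sum_e\gamma_e|\nabla_ef|^2$. Let $(u_j)$ be an orthonormal eigenbasis of $\mathcal E$ in the space $L^2_0(\nu)$ of centered functions, with $\mathcal E(u_j)=1/\tau_j$ and $\tau_1\ge\tau_2\ge\dots$. Since $R_\gamma(x,y)=\sum_j\tau_j(u_j(x)-u_j(y))^2$,
$$K:=\sum_j\tau_j=\frac12\sum_{x,y}R_\gamma(x,y)\nu_x\nu_y .$$
Minimizing $K$ under a linear constraint on $\gamma$ is a convex problem of the kind studied in [12].

Let $\mathbb G$ be the centered Gaussian process with covariance $\operatorname{Cov}_\nu$, and put $w(\nu)=\mathbb E\sup_{\operatorname{Lip}(f)\le1}\mathbb G(f)$. By duality, $w(\nu)$ is the least value of $\sum_e\rho_e\mathbb E|\pi_e|$ over random flows with $\mathbb G(f)=\sum_e\pi_e\nabla_ef$ for all $f$. By Thomson's principle, $K$ is the least value of $\sum_e\mathbb E\pi_e^2/\gamma_e$. It is attained by the electrical flow, which is linear in $\mathbb G$. Optimizing over $\gamma$ shows that $\mathcal K(\nu)$ is the infimum of $\sum_e\rho_e(\mathbb E\pi_e^2)^{1/2}$ over linear flows.

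For $F\colon V\to\mathbb R^Y$, let $\mathcal N_\nu(F)=\operatorname{tr}\operatorname{Cov}_\nu(F)^{1/2}$. This is the nuclear norm of the map $v\mapsto\langle v,F-\int Fd\nu\rangle$ into $L_0^2(\nu)$.

**Lemma 2.1.** *We have $\mathbb E\,OT(\hat\mu_n,\mu)\le\mathcal R_n(\mu)$. Moreover,*
$$\mathcal N_\nu(F)\le\sqrt{K\,\mathcal E(F)},\qquad\text{and hence}\qquad\mathcal N_\nu(F)\le\operatorname{Lip}(F)\,\mathcal K(\nu).\tag{3}$$

*Proof.* If $f$ is 1-Lipschitz, then $\mathcal E(f)\le\sum\gamma_e\rho_e^2$ and
$$\Big|\int f\,d(\hat\nu_n-\nu)\Big|^2\le\mathcal E(f)\sum_j\tau_j\Big(\int u_j\,d\hat\nu_n\Big)^2.$$
Thus $\mathbb E\,OT(\hat\nu_n,\nu)\le\mathcal K(\nu)/\sqrt n$. Coupling the two samples optimally gives
$$|\mathbb E\,OT(\hat\mu_n,\mu)-\mathbb E\,OT(\hat\nu_n,\nu)|\le2\,OT(\mu,\nu),\tag{4}$$
which proves the first claim. The map defining $\mathcal N_\nu(F)$ factors through the space with norm $\mathcal E^{1/2}$. The two factors have Hilbert–Schmidt norms $\sqrt{\mathcal E(F)}$ and $\sqrt K$. ∎

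**Lemma 2.2.** *For $n\ge2$ and $\varepsilon>0$ there is a measure $\nu$ with at most $n$ atoms such that*
$$OT(\mu,\nu)+w(\nu)/\sqrt n\le C\big(\mathbb E\,OT(\hat\mu_n,\mu)+\varepsilon\big).$$

*Proof.* Let $r_0(x)$ be the smallest radius of a closed ball around $x$ with mass at least $1/n$. The corresponding open ball contains no observation with probability at least $1/4$. Hence $\int r_0\,d\mu\le4\,\mathbb E\,OT(\hat\mu_n,\mu)$.

Put $r=r_0+\varepsilon$. Choose centers successively among the points $x$ at distance more than $4r(x)$ from all previous centers, minimizing $r$ up to a factor of two. Any two centers satisfy $\rho(x,y)>2\max(r(x),r(y))$. The procedure therefore stops after at most $n$ steps, and each Voronoi cell has mass at least $1/n$. Moving all mass to the nearest center gives $\nu$ with $OT(\mu,\nu)\le4\int r\,d\mu$.

Let $\|\cdot\|$ be the dual Lipschitz norm, $z_x=\delta_x-\nu$ and $k_x=\lfloor n\nu_x\rfloor\ge n\nu_x/2$. We use the following comparison [17, Lemma 4.6]: for independent symmetric variables, $\mathbb P(|g_i|>t)\le C\,\mathbb P(|\xi_i|>t)$ for all $i,t$ implies $\mathbb E\|\sum g_iz_i\|\le C\,\mathbb E\|\sum\xi_iz_i\|$. It applies when $g_i$ is standard normal and $\xi_i$ is a sum of Poisson$(1)$ many random signs. With random signs $\epsilon_i$ and $N\sim$ Poisson$(n)$, we obtain
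$$\sqrt n\,w(\nu)\le\sqrt2\,\mathbb E\Big\|\sum_x\sum_{i\le k_x}g_{xi}z_x\Big\|\le C\,\mathbb E\Big\|\sum_{i\le N}\epsilon_iz_{X_i}\Big\|\le Cn\,\mathbb E\,OT(\hat\nu_n,\nu).$$
Here $X_i\sim\nu$, and the last step uses $\mathbb E\lceil N/n\rceil\le2$ and desymmetrization. Conclude by (4). ∎

## 3 The Gap on Spheres

**Theorem 3.1.** *For every $d\ge6$ and $n\ge2$ there is a finitely supported probability measure $\mu$ on $S^d$ with*
$$0<\mathbb E\,OT(\hat\mu_n,\mu)\le C\,\mathcal R_n(\mu)/\sqrt{\log^*n}.$$

### 3.1 Configurations and Their Repetition

Write points of $\mathbb R^k\times\mathbb R^l$, where $l\ge3$, as $(p,q)$. A *$k$-configuration* consists of:

- a finite set $Q\subset\mathbb R^l$ containing $0$, a root $o\in\mathbb R^k\times\{0\}$, and terminals $x_y\in\mathbb R^k\times Q$ with weights $a_y>0$, indexed by a finite set $Y$;
- a smooth, compactly supported map $F\colon\mathbb R^k\times Q\to\mathbb R^Y$ that vanishes for $q=0$ and is $L$-Lipschitz in $q$, where $L\ge1$;
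- finitely many *wires* $I$ with weights $b_I\ge0$, each a segment in $\mathbb R^k\times Q$ parallel to one of the first $k$ axes.

Let $E_I$ be the Dirichlet energy of $F$ along the entire line containing $I$, and let $s=2\max_Q|q|+2\sup|F|$. The *gain* and the *defect* are
$$G=\sum_ya_yF_y(x_y),\qquad D=\|a\|_2\,s+\sum_Ib_I\sqrt{|I|\,E_I}.$$
Let $g=(g_y)$ be a standard Gaussian vector. For a random function $f$, with increment $\Delta_If$ along $I$, put
$$\mathcal A(f)=\mathbb E\sum_ya_yg_y\big(f(x_y)-f(o)\big),\qquad\mathcal B(f)=\sum_Ib_I\|\Delta_If\|_{L^2(\mathbb P)}.$$
Call $f$ *admissible* if every realization is 1-Lipschitz in $q$. For $k=0$ there are no wires, and we set $W=\sup\mathcal A(f)$ over admissible $f$. Our aim is a $0$-configuration in $\mathbb R^6$ with $W$ much smaller than $G/L$.

Let $\Pi f$ be the part of $\mathbb E[f\mid g]$ that is odd in $g$. The operator $\Pi$ is an orthogonal projection in $L^2(\mathbb P)$. It preserves Lipschitz bounds and satisfies $\mathcal A(\Pi f)=\mathcal A(f)$. Projections belonging to independent Gaussian vectors have orthogonal ranges.

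Now let $k\ge1$ and write $p=(p',t)$. A *copy of share $\alpha$* is the image of the configuration under a map
$$(p',t,q)\mapsto(p_0'+\theta p',\ t_0+\lambda t,\ u+\lambda q),$$
with $F$ multiplied by $\lambda$ and the weights $a,b$ multiplied by $\alpha/\lambda$. Each copy receives new labels and independent Gaussians. Its gain is $\alpha G$.

Fix $0<\delta\le1/10$. Suppose that
$$D\le\delta^3G,\qquad|\partial_tF|\le\delta.\tag{5}$$
After passing to a copy of share one, the support of $F$, the root, the terminals and the wires lie in $0<t<1$. For each wire parallel to the $t$-axis, put $\omega_I=\delta^{3/2}b_I\sqrt{|I|/(E_I+\varepsilon)}$ with $\varepsilon>0$ small. Sums over these wires then satisfy
$$\sum\omega_IE_I\le\delta^4G,\qquad\sum b_I^2|I|/\omega_I\le\delta G.\tag{6}$$
Add one such wire at $q=0$ with $b_I=0$. Choose its $\omega_I>0$ so that $N=\Omega/(\delta G)$ is an integer, where $\Omega=\sum\omega_I$.

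The *repetition* has $N$ rounds. It maintains a finite set $\tilde Q\subset\mathbb R^l$, a map $F'$ on $\mathbb R^k\times\tilde Q$, and finitely many *strands*. A strand $\sigma$ is a line $\{p'=p_\sigma',\,q=q_\sigma\}$ with $q_\sigma\in\tilde Q$. The strands carry weights $v_\sigma$ that sum to one. Initially $\tilde Q=\{0\}$, $F'=0$, and the only strand is the $t$-axis.

In each round, choose first a large power of two $M$ and then a small $\theta>0$, and put $\lambda=M^{-4}$. We write $o(1)$ for errors whose total is made as small as desired by these choices.

1. For each strand $\sigma$, take a three-dimensional cubic grid of $M^9$ points with mesh $\lambda s$, within distance $O(1/M)$ of $q_\sigma$. Keep the grids at distance at least $\lambda s$ from each other and from the old $\tilde Q$. For each grid point $u$, add $u+\lambda Q$ to $\tilde Q$. Extend the existing coordinates of $F'$ to these points by their values at $q_\sigma$.
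2. For each $\sigma$, each $u$ in its grid and each $t_0\in\{0,\lambda,\dots,1-\lambda\}$, consider the copy with $p_0'=p_\sigma'$ and share $\lambda v_\sigma M^{-9}/N$. Omit it if the old map has $|\partial_tF'(p_\sigma',t_0,q_\sigma)|>\delta$. Otherwise append its coordinates to $F'$, extended by zero outside $u+\lambda Q$.
3. Replace $\sigma$ by the strands $(\sigma,u,I)$, where $I$ runs over the wires parallel to the $t$-axis. This strand is the line through the images of $I$, and it has weight $v_\sigma M^{-9}\omega_I/\Omega$.

The shares $\alpha_\kappa$ of all copies $\kappa$, omitted or not, sum to one. Note that $F'$ is never changed over a point already in $\tilde Q$. We now regard $(t,q)$ as the new $q$-variable and take the origin as the new root.

**Lemma 3.2.** *With suitable wires, the retained copies form a $(k-1)$-configuration in $\mathbb R^{k-1}\times\mathbb R^{l+1}$. It satisfies $(1-2\delta)G\le G'\le G$, $D'/G'\le2D/G$ and*
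$$|F'(p',t,q)-F'(p',\tilde t,\tilde q)|\le(L+\delta)|q-\tilde q|+2\delta|t-\tilde t|.\tag{7}$$
*For every random $f$ that is 1-Lipschitz in $(t,q)$,*
$$\mathcal A'(f)\le\sum_{\kappa\text{ retained}}\big[\mathcal A_\kappa(f)-\mathcal B_\kappa(\Pi_\kappa f)\big]+\mathcal B'(f)+C\delta G.\tag{8}$$

*Proof. Gain and Lipschitz bound.* Different copies use orthogonal coordinates. By (6), each round increases the average over strands of $\int_0^1|\partial_tF'|^2dt$ by at most $\delta^4G/\Omega+o(1)$. This average therefore stays below $\delta^3+o(1)$. By Markov's inequality, a fraction at most $2\delta$ of the shares is omitted.

At a given point, consider the last copy whose support contains it. The earlier coordinates have $t$-derivative at most $\delta+o(1)$ there, so $|\partial_tF'|\le2\delta$.

Within one set $u+\lambda Q$, the Lipschitz constant in $q$ is at most $L$. For other pairs of points attached to the same old point, it is at most one by the definition of $s$. For pairs attached to different old points, it increases by $o(1)$. This proves (7).

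*Wires.* Keep the wires of the retained copies that are not parallel to the $t$-axis. Such a wire has length $\theta|I|$, and the energy of $F'$ along its line is $\lambda^2E_I/\theta+O(1)$. These wires contribute at most $D+o(1)$ to $D'$.

Each wire of a copy $\kappa$ parallel to the $t$-axis lies on a strand. Move it through the later rounds to a random descendant strand, chosen according to the weights. Each move displaces its endpoints by $O(\theta)$ in $p'$ and by $O(1/M)$ in $q$, with the parameters of that later round. The displacements in $q$ cost $o(1)$. For the displacements in $p'$, add axis-parallel wires of length $O(\theta)$ over the old value of $q$. They contribute $o(1)$ to $D'$.

On the final strand, the increment of $f$ along the moved wire satisfies
$$b_I\|\Pi_\kappa\Delta f\|\le\frac{\lambda b_I^2|I|}{\omega_I}+\omega_I\int_0^1\|\Pi_\kappa\partial_tf\|^2dt,$$
where the norms are those of $L^2(\mathbb P)$. Multiply by $\alpha_\kappa/\lambda$ and sum over $\kappa$ and $I$. By (6), the first terms total at most $\delta G$. The second terms total at most $\Omega/N=\delta G$ times the average over final strands of
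$$\int_0^1\sum_\kappa\|\Pi_\kappa\partial_tf\|^2dt\le1.$$
Thus $\sum_\kappa\mathcal B_\kappa(\Pi_\kappa f)$ is bounded by $2\delta G+o(1)$ plus the terms of the wires introduced so far.

*Roots.* We have
$$\mathcal A'(f)-\sum_\kappa\mathcal A_\kappa(f)=\sum_\kappa\frac{\alpha_\kappa}{\lambda}\|a\|_2\,\mathbb E\big[g_\kappa(f(o_\kappa)-f(0))\big],$$
with independent standard Gaussians $g_\kappa$. For fixed $\sigma$ and $t_0$, the roots form a cubic grid of $M^9$ points with mesh $\lambda s$. Let $o_*$ be a corner. Chaining along dyadic subcubes gives
$$\mathbb E\sum g_\kappa\big(f(o_\kappa)-f(o_*)\big)\le C\sum_{j\ge0}M^92^{-3j}\cdot2^{3j/2}\cdot2^j\lambda s\le CM^9\lambda s.$$
These terms total at most $C\|a\|_2s\le C\delta G$.

The remaining terms $\|f(o_*)-f(0)\|$ have total weight $O(M^{-1/2})$ in each round. Move $o_*$ to $(t,q)=0$ at bounded cost, and join it to the origin by wires. Since $F'$ vanishes there, these wires add nothing to $D'$. This proves (8).

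Finally, each round adds at most $M^{-5}\|a\|_2^2$ to $\|a'\|_2^2$, and $s'\le C$. Hence $\|a'\|_2s'=o(1)$, which gives the bound on $D'$. For $Q'$ take the finitely many values of $(t,q)$ used by the root, the terminals and the wires. ∎

### 3.2 Enlarging the Gap

Given a $0$-configuration, place $R$ replicas in orthogonal subspaces, with a common root and separate labels, and divide all weights by $R$. This preserves $G$, $L$ and $s$, does not increase $W$, and divides $\|a\|_2$ by $\sqrt R$. Moreover, the random variable
$$Z=\sup_{\operatorname{Lip}(f)\le1}\sum_ya_yg_y\big(f(x_y)-f(0)\big)$$
is bounded by an average of $R$ independent variables with mean $W$. For large $R$ we therefore have $\|Z\|_{L^2}\le W+\delta$, and $\|a\|_2s$ is as small as desired. We call this operation *dilution*.

**Lemma 3.3.** *Let $0<\delta\le1/10$. From a $0$-configuration with $G\ge1$ one obtains another, in a higher dimension, with*
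$$(1-2\delta)G+1\le G'\le G+1,\qquad L'\le L+3\delta,\qquad W'\le\sqrt{W^2+1}+C\delta G.$$

*Proof.* Dilute first. Choose large integers $A,r,\ell,r'$ in this order. Let $\chi\colon\mathbb R\to[0,1]$ be smooth and supported in $(-1,1)$, with $\chi(0)=1$.

Form a $1$-configuration with root $0$ from $r$ orthogonal replicas with weights $a/r$. Place the terminals $x_{jy}$ of the $j$-th replica at $t=j\ell$, and multiply its map by $\chi((t-j\ell)/(A\ell))$. For each terminal and each $i\le r'$, add two wires of weight $a_y/(rr')$. One runs from $(j\ell,x_{jy})$ to $(j\ell+i\ell/r',x_{jy})$, and the other from the root to $(j\ell+i\ell/r',0)$. The wires contribute at most $C\|a\|_1s/\sqrt A$ to the defect, so (5) holds.

Let $f$ be 1-Lipschitz in $(t,q)$. Let $\bar f_j(q)$ be the mean of $f(\cdot,q)$ over $[j\ell,(j+1)\ell]$, and let $m_j$ be the mean slope of $f(\cdot,0)$ on this interval. For $|q|\le s$, the mean slope at $q$ differs from $m_j$ by at most $2s/\ell$. Jensen's inequality, applied after mollification, gives
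$$\operatorname{Lip}\big(\bar f_j|_{\{|q|\le s\}}\big)^2\le1-m_j^2+4s/\ell.$$
Up to an error $2\ell/r'$, the difference between $f(j\ell,x_{jy})-f(0)$ and $\bar f_j(x_{jy})-\bar f_j(0)$ is an average of increments along wires. Therefore
$$\mathcal A(f)-\mathcal B(\Pi f)\le\frac{W+\delta}{r}\sum_j\big(1-\mathbb Em_j^2+4s/\ell\big)^{1/2}+\delta.$$

Let $g_0$ be a new standard Gaussian, and let $\bar m$ be the mean slope of $f(\cdot,0)$ on $[-A\ell,(r+A+1)\ell]$. We have $\mathbb E[g_0m_j]\le(\mathbb Em_j^2)^{1/2}$ and $|\bar m-r^{-1}\sum m_j|\le CA/r$. The Cauchy–Schwarz inequality in $\mathbb R^2$ yields
$$\mathcal A(f)-\mathcal B(\Pi f)+\mathbb E[g_0\bar m]\le\sqrt{W^2+1}+C\delta.\tag{9}$$

Rescale this interval to $[0,1]$ and apply the repetition. Each retained copy satisfies (9), with the slope term and the right side multiplied by its share. The same holds for omitted copies with $\mathcal A=\mathcal B=0$. Along each line $q=u$ the slopes telescope, so the sum over all copies is
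$$\sum_\kappa\alpha_\kappa\bar m_\kappa=f(1,0)-f(0,0)+o(1).$$
Add a terminal at $(1,0)$ with weight one and Gaussian $g_0$, and append the coordinate $t$ to $F'$. The assertions follow from Lemma 3.2. ∎

### 3.3 Reduction to Six Dimensions

**Lemma 3.4.** *Let $0<\delta\le1/10$. From any $0$-configuration with $G>0$ one obtains a $0$-configuration in $\mathbb R^6$ with $L'\le L+9\delta$ and $W'/G'\le C(W/G+\delta)$.*

*Proof.* Dilute first. Put $S=\sup|F|$, and let $\varepsilon\le S$ be at most half the smallest distance in $Q$. Join each pair $x,x'\in Q$ by its own path of $2\lceil|x-x'|/(2\varepsilon)\rceil$ edges, and interpolate $F$ linearly along it. This graph is bipartite, with $Q$ on side $0$, and $F$ changes by at most $L\varepsilon$ along each edge.

Assign to each vertex $v$ and each edge $e$ points $p_v,p_e\in\mathbb Z^3$, with all coordinates distinct. For $v\in e$, join $p_v$ to $p_e$ by three axis-parallel segments. Change the coordinates in the order $1,2,3$ if $v$ is on side $0$, and in the order $3,2,1$ otherwise. Two axis-parallel lines can meet only if they share a fixed coordinate. Hence the lines through segments of different vertices meet only at the points $p_e$, and then the two vertices are the endpoints of $e$.

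A partition of unity gives smooth maps $F_0,F_1$ on $\mathbb R^3$ with $|F_i|\le S$ and $|F_0-F_1|\le L\varepsilon$, such that $F_i=F(v)$ on all lines of each vertex $v$ on side $i$. Indeed, these conditions are convex and can be met locally by constant maps.

Choose $q_0,q_1\in\mathbb R^3$ on a ray with $|q_0|=S$ and $|q_1|=S+\varepsilon$. Define a $3$-configuration over $\{0,q_0,q_1\}$ as follows:

- The terminals are $(p_{x_y},q_0)$, and the root is $(p_0,0)$.
- The segments of a vertex on side $i$ become wires over $q_i$, with weight $\|a\|_1$.
- The map over $q_i$ is $F_i(p)\chi(p/A)$, where $\chi$ is a smooth cutoff equal to one near the origin.

Then $E_I=O(1/A)$. With sufficient dilution and $A$ large, the defect is at most $\delta^3G/4$.

For admissible $f$, put $\tilde f(x)=f(p_x,q_0)$ for $x\in Q$, and $\Xi=\sum_I|\Delta_If|$. Following the paths gives $|\tilde f(x)-\tilde f(x')|\le2|x-x'|+\Xi$. So the 2-Lipschitz function $\min_{x'}(\tilde f(x')+2|x-x'|)$ lies between $\tilde f-\Xi$ and $\tilde f$. Consequently,
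$$\mathcal A(f)\le2W+\delta G+\mathcal B(f).$$

Stretching a $p$-coordinate changes neither this inequality nor the gain or defect. We can therefore arrange (5) and apply Lemma 3.2 three times. Each time, an inequality $\mathcal A\le\beta G+\mathcal B$, applied to the functions $\Pi_\kappa f$, turns (8) into $\mathcal A'\le2(\beta+C\delta)G'+\mathcal B'$. After the third application no wires remain. ∎

*Proof of Theorem 3.1.* Start with one terminal of weight one at distance one from the root, with $G=L=1$. Apply Lemma 3.3 $m-1$ times with $\delta=1/(10m^2)$, and then Lemma 3.4. This gives a $0$-configuration in $\mathbb R^6$ with $L\le C$ and $W\le CG/\sqrt m$.

We next bound its size. Let $\mathsf S\ge2$ bound $1/\delta$, the dimension, the numbers of objects, the $C^2$ norm of the map and the diameter of its support. Let it also bound the gain, all nonzero weights and distances, and their reciprocals. Every parameter above is chosen to beat an error that is polynomial in $\mathsf S$ and decays polynomially in that parameter. Each preparatory step and each round thus replaces $\mathsf S$ by at most $\mathsf S^C$. A repetition has at most $\mathsf S^C$ rounds, so it replaces $\mathsf S$ by at most $\exp\exp(\mathsf S^C)$. The final size therefore satisfies $\log^*\mathsf S\le Cm$.

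Rescale the configuration into the unit ball, map it into $S^6\subset S^d$ by inverse stereographic projection, and normalize $\|a\|_2=1$. By Kirszbraun's theorem, $F$ extends to $S^d$ with Lipschitz constant $C$. Put
$$\mu=\tfrac12\delta_o+\tfrac12\sum_ya_y^2\delta_{x_y}.$$
Since $F(o)=0$, the covariance of $F$ dominates half its second moment matrix. A nuclear norm dominates the trace, so $\mathcal N_\mu(F)\ge G/2$. For any $\nu$, an optimal coupling gives
$$|\mathcal N_\mu(F)-\mathcal N_\nu(F)|\le C\sqrt{|Y|\,OT(\mu,\nu)}.$$
Together with (3), this shows $\mathcal R_n(\mu)\ge cG/\sqrt n$ for $n\ge\mathsf S^C$.

Let $N_y$ count the observations with label $y$. Gaussian symmetrization and the contraction principle give
$$\mathbb E\,OT(\hat\mu_n,\mu)\le\frac Cn\,\mathbb E\sup_f\sum_y\sqrt{N_y}\,g_y\big(f(x_y)-f(o)\big)\le\frac{CW}{\sqrt n}\,\mathbb E\max_y\sqrt{\frac{N_y}{na_y^2}}.$$
By a variance bound, the last expectation is at most $C$ once $n\ge\sum_ya_y^{-2}$. For large $n$, choose $m=\lfloor c\log^*n\rfloor$. For bounded $n$, any two-point measure works by Lemma 2.1. ∎

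## 4 The Matching Bound on Metric Spaces

**Theorem 4.1.** *For every $\mu$ with finite first moment on a Polish metric space and every $n\ge2$,*
$$\mathcal R_n(\mu)\le C\sqrt{\log^*n}\;\mathbb E\,OT(\hat\mu_n,\mu).$$

Fix $\nu$ with $2\le|V|\le n$ and a network $\gamma$. Replace each edge with $\gamma_e>0$ by an interval of length $1/\gamma_e$. On the resulting metric graph $\mathcal G$, put $\mathcal E(f)=\int|f'|^2$. Linear interpolation minimizes this energy, so (3) remains valid.

Integrals without a named measure refer to length, and $\|\cdot\|_2$ is the norm of $L^2(\nu)$. For open $U$, the space $H_0^1(U)$ consists of the $H^1$ functions that vanish outside $U$. A function is *harmonic in $U$* if it is $\mathcal E$-orthogonal to this space.

**Proposition 4.2.** *There are a random $f\in H^1(\mathcal G)$, defined jointly with $\mathbb G$, and a deterministic function $\lambda$ such that*
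$$|f'|\le\lambda\ \text{ a.e.},\qquad\int\lambda^2\le CK\log^*n,\qquad\mathbb E\,\mathbb G(f)\ge cK.$$

*Proof of Theorem 4.1.* Let $\pi$ be a measurable optimal flow for $\mathbb G$, and take $\gamma_e=\mathbb E|\pi_e|/\rho_e$. This network is connected, because $\mathbb G$ almost surely has nonzero flux across each cut. Also $\sum\gamma_e\rho_e^2=w(\nu)$. Proposition 4.2 gives
$$cK\le\mathbb E\sum_e\pi_e\nabla_ef\le\sum_e\gamma_e\rho_e\int_e\lambda\le\Big(w(\nu)\int\lambda^2\Big)^{1/2}.$$
Hence $K\le Cw(\nu)\log^*n$, and $\mathcal K(\nu)^2\le w(\nu)K\le Cw(\nu)^2\log^*n$. This also holds trivially for a point mass. Now apply Lemma 2.2. ∎

If $K\le128\tau_1$, the proposition holds with $f=\tau_1\operatorname{sign}(\mathbb G(u_1))u_1$. From now on we assume $K>128\tau_1$.

### 4.1 A Nested Family of Bumps

Put $h_k=16^{-k}$ for $k\in\mathbb Z$, and $Z_j=2^{-j}\mathbb Z\cup[0,j^{-2}]$ for $j\ge1$. A *bump* $B$ consists of a level $k_B$ and an $H^1$ function $\psi_B\colon\mathcal G\to[0,1]$. We require that $V_B=\{\psi_B>0\}$ be connected and that $0<\nu(V_B)\le1/2$. Write $h_B=h_{k_B}$ and $t_B=h_B\sqrt{\nu(V_B)}$.

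**Lemma 4.3.** *There are a universal integer $D_0\ge1$ and a finite family of bumps with the following properties.*

- **(B1)** *$\sum t_B\asymp K$, $h_B^2\mathcal E(\psi_B)\le Ct_B$ and $\nu(\psi_B\ge3/8)\ge c\,\nu(V_B)$.*
- **(B2)** *If $A\ne B$, $V_A\cap V_B\ne\emptyset$ and $j=k_B-k_A\ge0$, then $j\ge1$, $V_B\subset V_A$ and $\psi_A(V_B)\cap Z_j=\emptyset$. Nested chains have length at most $C\log n$.*
- **(B3)** *$\|v\|_2^2\le Ct_B\,\mathcal E(v)$ for $v\in H_0^1(V_B)$.*
- **(B4)** *For $0\le s\le1/8$ and $w=(\psi_B-s)_+$, the inequality $\int w'^2z^2\le6\int w^2z'^2$ holds on a subspace of $H^1(\mathcal G)$ of codimension at most $D_0$.*
- **(B5)** *If, for $B$ in a subfamily, $\phi_B$ vanishes outside $V_B$ and $\|\phi_B\|_2\ge\beta t_B$, then $\mathcal N_\nu((\phi_B))\ge c\beta\sum t_B$.*

*Proof. Step 1: heat kernels.* Let $p_t$ be the heat kernel of $\mathcal E$ with respect to $\nu$. Call $(t,z)\in2^{\mathbb Z}\times V$ *good* if $p_t(z,z)\ge64$ and $p_{2t}(z,z)\ge p_t(z,z)/8$. We claim that
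$$\sum_{\text{good}}t\,p_t(z,z)\nu_z\asymp K.\tag{10}$$
The upper bound follows from $K=\sum_z\nu_z\int_0^\infty(p_t(z,z)-1)\,dt$. Times with $p_t(z,z)<64$ contribute at most $64\tau_1$ to this integral. For the lower bound, put $a_t=tp_t(z,z)$ at dyadic times with $p_t(z,z)\ge64$. Then $a_t\le2a_{t/2}$ if $(t/2,z)$ is good, and $a_t\le a_{t/2}/4$ otherwise. Summation proves (10).

For a good pair, let $m=1/p_t(z,z)$ and $u=m\,p_t(\cdot,z)$, extended linearly along edges. Then
$$\int u\,d\nu=m,\qquad m/8\le\|u\|_2^2\le m,\qquad\mathcal E(u)\le m/t.$$
For dyadic $a\ge1/32$, put $\varphi_a=\min(1,(u/a-1)_+)$. We have
$$\sum_aa^2\big(\nu(\varphi_a>0)+t\,\mathcal E(\varphi_a)\big)\le3m,\qquad\sum_aa^2\nu(\varphi_a=1)\ge\frac1{16}\int_{u>1/16}u^2d\nu\ge\frac m{256}.$$
Hence each good pair $i=(t_i,z)$ has a truncation $\varphi_i$ such that, with $S_i=\{\varphi_i>0\}$ and $m_i=\nu(S_i)>0$,
$$\nu(\varphi_i=1)\ge cm_i,\qquad\mathcal E(\varphi_i)\le Cm_i/t_i.$$
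Put $\Lambda_i=p_{t_i}(z,z)\nu_z$. Since $1_{S_i}\le32u$, we have $m_i\le1/2$ and
$$\sum_{i:\,t_i=t}\Lambda_i1_{S_i}\le32\quad\text{on }V.\tag{11}$$
Keep finitely many pairs for which (10) still holds. Assign to $i$ the level $k$ with $t_i\le h_k\sqrt{m_i}<16t_i$.

*Step 2: disjoint supports.* Independently take Poisson$(\theta\Lambda_i)$ many occurrences of each $i$. Order the occurrences within each level by increasing $t_i$, and put
$$\zeta_i=\min\Big(2\varphi_i-1,\ 1-2\max_{i'\text{ before }i}\varphi_{i'}\Big)_+ .$$
Within a level these functions have disjoint supports. For two indices of the same level, $t_i/m_i\le256\,(t_{i'}/t_i)\,t_{i'}/m_{i'}$. By (10) and (11),
$$\mathbb E\sum_i\frac{t_i}{m_i}\sum_{i'\text{ before }i}\nu(S_i\cap S_{i'})\le C\theta^2K.\tag{12}$$
Summing over the occurrences of level $k$, define $\zeta^{k}=\sum\zeta_i$, $\omega_k=\sum h_km_i^{-1/2}1_{\{\zeta_i>0\}}$ and
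$$P_k=\int_{\zeta^k=1}\omega_k\,d\nu,\qquad Q_k=\int\omega_k\,d\nu+h_k^2\mathcal E(\zeta^k).$$
For a small universal $\theta$, (12) gives $\mathbb E\sum P_k\ge cK$. Since $\mathcal E(\zeta^k)\le4\sum\mathcal E(\varphi_i)$, also $\mathbb E\sum Q_k\le CK$. So some realization has $\sum(P_k-\kappa Q_k)\ge cK$, with a universal $\kappa>0$.

Restrict the levels to a suitable residue class modulo a large universal integer $q$. The sums $P,Q$ over this class satisfy $P\ge\kappa Q$ and $Q\ge cK/q$.

*Step 3: nesting.* Put $\Lambda=8/\kappa$ and $\vartheta_j(u)=\min(1,j^22^j\operatorname{dist}(u,Z_j))$. Let $H$ be a $C^1$ function equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$, with $0\le H'\le4$.

We construct functions $\Psi_k$ and shifts $a_k\in[0,1/8]$ in order of increasing level. Set
$$\tilde\zeta^k=\min\Big(\zeta^k,\ \min_{l<k}\vartheta_{k-l}(\Psi_l-a_l)\Big).$$
Let $\Psi_k$ minimize $h_k^2\mathcal E(\Psi)-\Lambda\int H(\Psi)\omega_k\,d\nu$ over $H_0^1(\{\tilde\zeta^k>0\})$. Truncation shows $0\le\Psi_k\le1$, and comparison with zero gives $h_k^2\mathcal E(\Psi_k)\le\Lambda Q_k$.

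For $a$ uniform on $[0,1/8]$, the event $\vartheta_j(u-a)<1$ has probability at most $Cj^{-2}$. We can therefore choose $a_k$ such that
$$\sum_{l>k}\int_{\{\vartheta_{l-k}(\Psi_k-a_k)<1\}}\omega_l\,d\nu\le C\sum_{l>k}(l-k)^{-2}Q_l.$$
For $q$ large enough it follows that
$$\sum_k\int_{\tilde\zeta^k=1}\omega_k\,d\nu\ge\frac{\kappa Q}2,\qquad\sum_kh_k^2\mathcal E(\tilde\zeta^k)\le Q+\Lambda Q\sum_{j\ge q}j^464^{-j}\le2Q.$$
Comparing $\Psi_k$ with $\tilde\zeta^k$ gives $\sum_k\int_{\Psi_k>1/2}\omega_k\,d\nu\ge\kappa Q/4$.

Take as the sets $V_B$ those components of $\{\Psi_k>a_k\}$ that have positive mass, at least a fraction $\kappa/8$ of which lies in $\{\Psi_k>1/2\}$. Put $\psi_B=(\Psi_k-a_k)1_{V_B}$. Each $V_B$ lies in one set $\{\zeta_i>0\}$, so $\omega_k\nu(V_B)\le t_B$ there. Hence $\sum t_B\ge\kappa Q/8\ge cK$.

The Euler–Lagrange equation gives
$$\mathcal E(\psi_B,v)\le\frac{2\Lambda}{t_B}\int_{\Psi_k>1/2}v\,d\nu\qquad\text{for }0\le v\in H_0^1(V_B).\tag{13}$$
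Taking $v=\psi_B$ proves the energy bound in (B1). For $l<k$, the interval $(\Psi_l-a_l)(V_B)$ avoids $Z_{k-l}$, and in particular avoids $0$. This proves the first part of (B2). It implies $t_B\le16^{-j}t_A$ for nested bumps whose levels differ by $j$.

*Step 4: spectral properties.* For dyadic $\tau$, the bumps with $t_B\in[\tau,2\tau)$ have disjoint supports. If the subfamily in (B5) contains $n_\tau\ge1$ of them, the centered operator has at least $\max(1,n_\tau-1)$ singular values of size at least $\beta\tau/2$. Here we used $\nu(V_B)\le1/2$. Summing over $\tau$ proves (B5). Applying it to $h_B\psi_B$, together with (3), gives $\sum t_B\le CK$.

Let $N_B(r)$ be the number of eigenvalues of $\|\cdot\|_2^2$ relative to $\mathcal E$ on $H_0^1(V_B)$ that exceed $r$. For disjoint supports, the min-max principle gives in the same way $\sum_BN_B(r)\le2\,\#\{j:\tau_j>r/2\}$. Therefore
$$\sum_Bt_BN_B(\sigma t_B)\le CK/\sigma\qquad\text{for all }\sigma>0.$$
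By Markov's inequality, after discarding a small fraction of $\sum t_B$ we have $N_B(Ct_B)=0$ and $N_B(t_B/(16\Lambda))\le D_0$. The first statement is (B3).

For (B4), use $v=wz^2$ in (13). Since $w\ge1/4$ on $V_B\cap\{\Psi_k>1/2\}$,
$$\mathcal E(wz)\le\int w^2z'^2+\frac{8\Lambda}{t_B}\|wz\|_2^2.$$
Under at most $D_0$ linear conditions on $z$, the last term is at most $\mathcal E(wz)/2$. Then (B4) follows from $(1+\sqrt2)^2\le6$.

Finally, each dyadic class contains at most $n$ bumps, so we may discard those with $t_B<cK/n$. This bounds the length of nested chains. ∎

Call $s>0$ *regular* if it belongs to every $Z_j$. This holds for all positive $s\in2^{-p}\mathbb Z\cap[0,p^{-2}]$ with $p\in\mathbb N$. For regular $s$, call $A$ an *$s$-ancestor* of $B$ if $V_B\subset\{\psi_A>s\}$.

By (B2), if $k_B>k_A$, then $V_B$ is either contained in or disjoint from $\{\psi_A>s\}$. So the ancestor relation defines a forest on every subfamily, and incomparable bumps have disjoint sets $\{\psi>s\}$. If $B$ is $j$ generations below $A$, then $\psi_A$ oscillates by at most $2^{-j}$ on $V_B$, and $t_B\le2^{-j}t_A$. The *$s$-depth* of a subfamily is the length of its longest chain.

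### 4.2 Harmonic Maps Have Small Rank on Deep Bumps

Put $M=100D_0$. For a positive semidefinite matrix $E$, let $\operatorname{res}E$ be the sum of all but its $M$ largest eigenvalues.

Let $p$ be a sufficiently large integer and $\eta=2^{-p}$. Let $s<s'\le1/8$ be regular, with $s'-s\ge p^{-2}$. Define
$$U_B=\{\psi_B>s\},\qquad w_B=(\psi_B-s)_+,\qquad\chi_B=\min(1,w_B/\eta).$$
A family is *clean* if $\chi_A=1$ on $V_B$ whenever $A$ is an $s$-ancestor of $B$ within the family.

**Lemma 4.4.** *Let $\mathcal H$ be a clean family of $s$-depth at most $2^p$, and let $F\in H^1(\mathcal G;\mathbb R^Y)$ be harmonic in all $U_B$ with $B\in\mathcal H$. Let $\mathcal T\subset\mathcal H$ be an $s$-antichain whose members have at least $p^8$ $s'$-ancestors in $\mathcal H$. Then*
$$\sum_{B\in\mathcal T}\operatorname{res}\int\chi_B\,F'\otimes F'\le2^{-4p}\mathcal E(F).$$

*Proof.* First consider a map $z$ into $\mathbb R^M$ with the same harmonicity. For $\varphi\ge0$, put $E(\varphi)=\int\varphi\,z'\otimes z'$ and $\Delta(\varphi)=\det E(\varphi)^{1/M}$. By Minkowski's determinant inequality, $\Delta$ is superadditive.

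Set $J=p^2$ and $\varepsilon=2^{-10p}$. Fix $A\in\mathcal H$ and write $w=w_A$. Let $B$ range over the bumps exactly $J$ $s$-generations below $A$, and put $b_B=\inf_{V_B}w^2$. We claim that
$$\sum_Bb_B\Delta(\chi_B)\le0.99\,\Delta(w^2)+\varepsilon\operatorname{tr}E(\chi_A).\tag{14}$$
The left side is at most $\Delta(w^2)$. So (14) is immediate if $E(w^2)$ has an eigenvalue at most $\varepsilon^M\operatorname{tr}E(\chi_A)$.

Otherwise let $y=E(w^2)^{-1/2}z$, so that $\int\chi_A|y'|^2\le\varepsilon^{-M}$. By (B4), an orthogonal projection $u$ of $y$, of corank at most $D_0$, satisfies
$$\int w'^2|u|^2\le6e,\qquad e:=\int w^2|u'|^2\ge M-D_0.$$
Likewise, for each $B$ choose an orthogonal projection $P_B$ of corank at most $D_0$ such that $P_Bu$ satisfies (B4) for $w_B$.

Testing harmonicity against $w^2u$ gives $e=-\int(w^2)'\langle u,u'\rangle$. Testing it against $\chi_B(w^2-b_B)P_Bu$ gives
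$$\int\chi_B(w^2)'\langle u,P_Bu'\rangle=-\int(w^2-b_B)\big(\chi_B|P_Bu'|^2+\chi_B'\langle P_Bu,u'\rangle\big).$$
By (B4), the right side has modulus at most $2^{1-J}(1+\sqrt6/\eta)\int_{U_B}|u'|^2$. These bounds sum to at most $2^{3-J+p}\varepsilon^{-M}\le1$. Cauchy–Schwarz and convexity now give $e-1\le2\sqrt{6eX}$, where
$$X=\int w^2\Big[\Big(1-\sum_B\chi_B\Big)|u'|^2+\sum_B\chi_B|(I-P_B)u'|^2\Big].$$
Hence $X\ge M/25$.

Let $A_B=\int w^2\chi_B\,y'\otimes y'$, and let $\sigma_B$ be the sum of its $D_0$ largest eigenvalues. Then $X\le M-\sum\operatorname{tr}A_B+\sum\sigma_B$. Halve these $D_0$ eigenvalues and apply the arithmetic–geometric mean inequality. This gives
$$\sum_B(\det A_B)^{1/M}\le\frac{2^{1/100}}M\sum_B\Big(\operatorname{tr}A_B-\frac{\sigma_B}2\Big)\le2^{1/100}\Big(1-\frac X{2M}\Big)\le0.99.$$
Since $b_B\Delta(\chi_B)\le(\det A_B)^{1/M}\Delta(w^2)$, this proves (14).

On $U_B$ we have $\chi_A-w^2\ge1-b_B-2^{1-J}$. Combining (14) with $\Delta(\chi_A)\ge\Delta(w^2)+\Delta(\chi_A-w^2)$ yields
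$$\sum_B(1+b_B/100)\Delta(\chi_B)\le\Delta(\chi_A)+3\varepsilon\operatorname{tr}E(\chi_A).\tag{15}$$

Split $\mathcal H$ into $J$ forests according to the $s$-generation modulo $J$. Let $n(B)$ count the $s'$-ancestors of $B$ in its own forest, and put
$$\beta_B=\min\big(2^{5p},(1+p^{-4}/100)^{n(B)}\big).$$
A child $B$ of $A$ in such a forest satisfies $\beta_B\le(1+b_B/100)\beta_A$. Moreover, $\sum_A\operatorname{tr}E(\chi_A)\le2^p\mathcal E(z)$. Iterating (15) therefore gives $\sum\beta_B\Delta(\chi_B)\le2\mathcal E(z)$ on every antichain of each forest.

Each member of $\mathcal T$ has at least $p^6$ $s'$-ancestors in one of the forests. It thus has an $s$-ancestor with $\beta=2^{5p}$. Taking the topmost bumps with this value in each forest, superadditivity gives
$$\sum_{B\in\mathcal T}\Delta(\chi_B)\le2J\,2^{-5p}\mathcal E(z).$$

Finally, take $z=\Gamma F$ with a standard Gaussian $M\times|Y|$ matrix $\Gamma$. Then $\mathbb E\,\mathcal E(z)=M\mathcal E(F)$. If $E$ has eigenvalues $e_1\ge e_2\ge\dots$, grouping them in blocks of $M$ and using superadditivity gives
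$$\mathbb E\det(\Gamma E\Gamma^\top)^{1/M}\ge c\sum_{j\ge1}e_{jM}\ge\frac cM\operatorname{res}E.$$
The assertion follows for large $p$. ∎

### 4.3 Iteration and Stopping

Let $p_0$ be a large universal power of two, and put
$$p_{i+1}=2^{p_i/64},\qquad s_i=p_i^{-2}/4,\qquad T_i=2^{p_i/2}.$$
Each $s_i$ is regular, and $T_{i-1}=p_i^{32}$. Set $W_B=\{\psi_B>s_0\}$ and $\phi_B=h_B(\psi_B-s_0)_+$. By (B1), $\|\phi_B\|_2\ge ct_B$ and $\mathcal E(\phi_B)\le C_1t_B$, with constants independent of $p_0$.

**Lemma 4.5.** *Let $\mathcal S$ have $s_i$-depth at most $T_i$, and put $G=\sum_{\mathcal S}t_B$. There are a totally ordered subfamily $\mathcal S'$ and functions $\tilde\phi_B\in H_0^1(W_B)$, $B\in\mathcal S'$, such that:*

1. *$\sum_{\mathcal S\setminus\mathcal S'}t_B+\sum_{\mathcal S'}\|\tilde\phi_B-\phi_B\|_2\le3G\sum_{l=1}^ip_l^{-1}$;*
2. *$\sum_{\mathcal S'}\mathcal E(\tilde\phi_B)\le C_1G\prod_{l=1}^i(1+2^{-p_l})$;*
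3. *the values of $(\tilde\phi_A)_{A<B}$ on $W_B$ span a space of dimension at most $T_0+i(M+D_0)$.*

*Proof.* For $i=0$, order the bumps by level and keep the functions $\phi_B$. For the induction step, write $p=p_i$ and $s'=s_{i-1}$.

Choose $s$ uniformly from $[s_i,2s_i)\cap\eta\mathbb Z$. Each $s_i$-ancestor $A$ of $B$ satisfies $\psi_A(V_B)\subset(s,s+\eta)$ for at most one choice of $s$. So, for some $s$, we obtain a clean family by discarding bumps of total weight at most $(T_i\eta/s_i)G\le G/p$.

Divide its $s'$-generations periodically into *blocks* of length $p^{10}$, separated by *buffers* of length $2p^8$. For a suitable shift, the buffers have weight at most $2G/p^2$. Buffer bumps will not belong to $\mathcal S'$. Apply the induction hypothesis to each block, and order the blocks by generation.

We now process the blocks in order. Let $F$ be the vector of the current functions from all earlier blocks. Let $\mathcal H$ consist of the next block and the second half of the preceding buffer. Modify $F$ in two steps.

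First, replace $F$ by its harmonic extension inside each inclusion-maximal set $V_B$ with $B\in\mathcal H$. This does not increase the energy.

Second, let $\mathcal T$ consist of the members of the next block that have no $s$-ancestor in that block. For $B\in\mathcal T$, let $Y_B=\operatorname{span}F(V_B)$. Consider the vectors $v\in Y_B$ that are orthogonal to the $M$ leading eigenvectors of $\int\chi_BF'\otimes F'$ and for which $\langle v,F\rangle$ lies in the subspace from (B4). Let $P_B$ be the orthogonal projection onto them. Replace $F$ by
$$F-\sum_{B\in\mathcal T}\chi_BP_BF.$$
On $\{\chi_B=1\}$, the new values span a space of dimension at most $M+D_0$. By cleanliness, every set $W_A$ of the next block lies in one of these sets.

By (B4) and Lemma 4.4, the correction has energy at most
$$14\eta^{-2}\sum_{B\in\mathcal T}\operatorname{res}\int\chi_BF'\otimes F'\le14\cdot2^{-2p}\mathcal E(F).$$
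It is $\mathcal E$-orthogonal to $F$. There are at most $T_i=2^{p/2}$ blocks, which proves assertion 2.

Both steps replace a value of $F$ in some $V_B$, $B\in\mathcal H$, by an element of $\operatorname{span}F(V_B)$. If $A$ belongs to an earlier block, then $V_A\subset V_B$ is impossible, because $A$ has fewer $s'$-ancestors than $B$. So $V_B$ is contained in or disjoint from $W_A$. It follows that the modifications preserve all support conditions and all dimension bounds obtained earlier. This proves assertion 3.

The change $v_A$ of an earlier coordinate is supported in disjoint sets $V_B\subset W_A$, each at least $p^8$ generations below $A$. By (B3), $\|v_A\|_2^2\le C2^{-p^8}t_A\mathcal E(v_A)$. Also $\sum_A\mathcal E(v_A)\le CG$. By Cauchy–Schwarz, processing one block adds at most $C2^{-p^8/2}G$ to the sum in assertion 1. The total over all blocks is at most $G/p$. ∎

*Proof of Proposition 4.2.* By (B2), Lemma 4.5 applies to the whole family with some $i\le C\log^*n$. Let $r\le C\log^*n$ be the dimension bound in assertion 3, and let $\Pi_B$ be the orthogonal projection onto the space described there.

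Take independent standard Gaussians $g_B$ with signs $\xi_B$. Define recursively
$$\theta_B=1\big\{|\Pi_B(\theta_A\xi_A)_{A<B}|^2\le2r\big\},\qquad f=\sum_B\theta_B\xi_B\tilde\phi_B.$$
The variables $\theta_A\xi_A$ are martingale differences bounded by one. Markov's inequality therefore gives $\alpha_B:=\mathbb P(\theta_B=1)\ge1/2$.

Put $F=(\tilde\phi_B)$. At almost every point $x$, consider the last $B$ with $\theta_B\tilde\phi_B'(x)\ne0$, if there is one. Then $x\in W_B$, and $(\tilde\phi_A'(x))_{A<B}$ lies in the range of $\Pi_B$. Thus
$$|f'|\le\lambda:=(\sqrt{2r}+1)|F'|,\qquad\int\lambda^2\le CK\log^*n.$$

By (B5) and assertion 1, for $p_0$ large enough,
$$\mathcal N_\nu\big((\alpha_B\tilde\phi_B)\big)\ge\mathcal N_\nu\big((\alpha_B\phi_B)\big)-\sum_B\|\tilde\phi_B-\phi_B\|_2\ge cK.$$
Duality for the nuclear norm gives a contraction $U\colon\mathbb R^{\mathcal S'}\to L_0^2(\nu)$ with $\sum_B\alpha_B\langle Ue_B,\tilde\phi_B\rangle\ge cK$. We can therefore make $(g_B)$ and $\mathbb G$ jointly Gaussian with $\mathbb E[g_B\mathbb G(\phi)]=\langle Ue_B,\phi\rangle$. Since $\mathbb E[g_A\theta_B\xi_B]=\sqrt{2/\pi}\,\alpha_B1_{\{A=B\}}$, conditioning on $(g_B)$ yields
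$$\mathbb E\,\mathbb G(f)=\sqrt{2/\pi}\sum_B\alpha_B\langle Ue_B,\tilde\phi_B\rangle\ge cK.\qquad∎$$

## 5 Limit Distributions and Testing for Goodness of Fit

In this section $\mathcal X$ is compact. Let $\mathbb G_\mu$ be the centered Gaussian process with covariance $\operatorname{Cov}_\mu$.

**Corollary 5.1.** *If $\liminf_n\sqrt n\,\mathcal R_n(\mu)<\infty$, then*
$$\sqrt n\,OT(\hat\mu_n,\mu)\xrightarrow{\ \mathcal D\ }\sup_{\operatorname{Lip}(f)\le1}\mathbb G_\mu(f)<\infty.$$
*Conversely, if $\sqrt n\,OT(\hat\mu_n,\mu)$ is tight, then $\sqrt n\,\mathcal R_n(\mu)=O(\sqrt{\log^*n})$.*

*Proof.* The hypothesis provides measures $\nu_k\to\mu$ and networks with $\sum\gamma_e\rho_e^2\le1$ and uniformly bounded $K$. Let $\mathcal F$ be a countable, uniformly dense set of 1-Lipschitz functions. Along a subsequence, the energies converge on $\operatorname{span}\mathcal F$ to a quadratic form that is at most one on $\mathcal F$. Let $\mathsf H$ be the associated Hilbert space.

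The bound on $K$ passes to finite orthonormal families in the limit, and functions of zero energy have zero variance. So $f\mapsto f-\int f\,d\mu$ is a Hilbert–Schmidt operator from $\mathsf H$ to $L^2(\mu)$. It has a centered kernel $\Theta\in L^2(\mu;\mathsf H)$. Almost surely,
$$\sqrt n\,OT(\hat\mu_n,\mu)=\sup_{f\in\mathcal F}\Big\langle f,\ n^{-1/2}\sum_i\Theta(X_i)\Big\rangle_{\mathsf H}.$$
The central limit theorem in $\mathsf H$ and the continuous mapping theorem give the first assertion.

By the Efron–Stein inequality, $\sqrt n\,OT(\hat\mu_n,\mu)$ has bounded variance. Tightness therefore bounds its mean, and Theorem 4.1 applies. ∎

**Example.** On the circle of length one, join consecutive atoms of $\nu$ by resistors equal to the lengths of the arcs between them. Then $\sum\gamma_e\rho_e^2\le1$ and $R_\gamma\le1/4$. Hence $\sqrt n\,\mathcal R_n(\mu)\le8^{-1/2}$ for every $\mu$, and Corollary 5.1 recovers the assumption-free limit law of [14] in dual form.

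**Remark.** To test $\mu=\mu_0$ at level $\alpha$, reject if
$$OT(\hat\mu_n,\mu_0)>\mathcal R_n(\mu_0)+\operatorname{diam}(\mathcal X)\sqrt{\log(1/\alpha)/(2n)}.$$
By Lemma 2.1 and the bounded differences inequality, this test is valid for every $n$. By (1), its first term exceeds the null mean by a factor of at most $C\sqrt{\log^*n}$, whether or not a limit law exists.

## 6 Discussion and Outlook

The quantity $\mathcal R_n$ replaces the one-dimensional formulas for the purpose of determining rates, and (2) describes its worst-case accuracy exactly. The constants in our proofs are large, and we have not tried to optimize them.

Several questions remain. The dimension six in Lemma 3.4 comes from three dimensions for the wires and three for the grids of roots, and we do not claim that it is minimal. The two conditions in Corollary 5.1 differ by $\sqrt{\log^*n}$, so they do not give an exact criterion for the limit law. Finally, our argument uses the dual Lipschitz norm throughout. It applies to the costs $\rho^p$ with $0<p\le1$, which are again metrics, but not directly to $p>1$.
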